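# All monochromatic arm exponents of planar percolation, and their sharp asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\xi_k$ be the monochromatic $k$-arm exponent of critical site percolation on the triangular lattice. For every $k\ge2$ we express $\xi_k$, through a KPZ relation, in terms of the critical moment of one explicit random linear recurrence. We deduce that
$$\xi_k-\frac{k^2-1}{12}\sim\frac{\sqrt k}{(2\pi)^{3/2}}\Big(\frac{\sqrt3}{2}\Big)^k .$$
Thus the monochromatic and polychromatic exponents merge exponentially fast. The starting point is an exact colour-switching identity for arms of a single colour.

## 1. Introduction

The probability that $k$ disjoint black paths cross an annulus of fixed large inner radius and outer radius $R$ is $R^{-\xi_k+o(1)}$. When the colours are prescribed and both occur, the exponent is $\alpha_k=(k^2-1)/12$ [ADA, SW]. The following is known in the monochromatic case.

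* Lawler, Schramm and Werner [LSW] proved $\xi_1=5/48$.
* Beffara and Nolin [BN] proved that $\xi_k$ exists and that $\alpha_k<\xi_k<\alpha_{k+1}$.
* Gwynne, Holden and Miller [GHM] proved a KPZ relation that turns SLE dimensions into Brownian motion dimensions. They asked for the dimension of the CLE thin gasket, which for percolation corresponds to the backbone exponent $\xi_2$. Nolin, Qian, Sun and Zhuang [NQSZ] found $\xi_2=0.35666\ldots$
* Cai [C] determined $\xi_3=0.76928\ldots$ as the spectral threshold of an integral operator. He also states a spectral characterization for $k\ge4$. There the operators are built by a recursion, and the proof is sketched in a supplementary note.

For large $k$, the best estimate I know is the Beffara–Nolin interval, of width $(2k+1)/12$. Numerically $\xi_k-\alpha_k$ is close to $0.1$ for all $k\le7$ [C]. The fit proposed by Jacobsen and Zinn-Justin [JZ] makes this gap grow linearly. In fact it tends to zero. Put
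$$\rho_k=\frac{\Gamma(k/2)}{2\pi^{3/2}\,\Gamma((k+1)/2)}\Big(\frac{\sqrt3}{2}\Big)^k .$$

**Theorem 1.** As $k\to\infty$,
$$\xi_k=\frac{k^2-1}{12}+\frac k2\,\rho_k\big(1+O(\rho_k^{1/8})\big).$$

This follows from an exact description of every $\xi_k$. Let $(U_n,V_n)$ be i.i.d. on $(0,\infty)^2$ with density
$$\frac{8}{27\,\Gamma(1/3)^3}\int_0^1\!\!\int_0^u\!\!\int_0^\infty\big[(x+y)(1+v-x+r)(u-y+r)\big]^{-5/3}\,dr\,dy\,dx. \tag{1}$$
Set $X_1=1$, $X_n=0$ for $n\le0$, and
$$X_{n+1}=U_nX_n-V_{n-k+1}X_{n-k+1}\qquad(n\ge1).\tag{2}$$
Let $N=\min\{n\ge1:X_{n+1}\le0\}$ and
$$\theta_k=\sup\Big\{\theta\ge0:\ \sum_{n\ge1}E[X_n^\theta;\,N\ge n]<\infty\Big\}.$$

**Theorem 2.** For every $k\ge2$,
$$\xi_k=\frac{(k+3\theta_k)^2-1}{12}.$$
Moreover, $\theta_k$ is the unique $\theta\in(0,1/3)$ at which the operator
$$\mathcal Kh(x,y_1,\dots,y_{k-1})=E\big[h(Ux-y_1,y_2,\dots,y_{k-1},Vx);\ Ux>y_1\big]$$
has spectral radius $1$. Here $\mathcal K$ acts on functions on $(0,\infty)\times[0,\infty)^{k-1}$ that are homogeneous of degree $\theta$ and bounded on the unit simplex.

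The law (1) is the same for all $k$, which enters only as the delay in (2). This characterization differs from Cai's, and its proof uses neither [C] nor [NQSZ].

Section 2 proves that the monochromatic probability equals the probability that $k$ interfaces cross the annulus without forming a directed circuit. Sections 3 and 4 analyse (2). Sections 5–7 follow the strategy of [GHM]: on a quantum gravity surface, the contacts between neighbouring interfaces become independent stable subordinators.

Indices $j$ are taken modulo $k$, except on universal covers.

## 2. Colour switching with one colour

Fix a finite loopless triangulation of a $k$-gon, $k\ge2$. Its boundary vertices are $a_1,\dots,a_k$ in counterclockwise order, and $o$ is a distinguished inner vertex. The other inner vertices are *sites*. An *arm system* in a black and white colouring of the sites consists of simple paths $\gamma_j$ from $a_j$ to $o$, disjoint except at $o$, all of whose sites are black.

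A *web* consists of disjoint self-avoiding dual paths $\eta_1,\dots,\eta_k$. The path $\eta_j$ enters through the edge $a_{j-1}a_j$ and ends at its first triangle containing $o$. Let $L_j$ and $R_j$ be the sets of left and right endpoints of the edges it crosses. The successive right endpoints, followed by $o$, form the *right walk* of $\eta_j$.

Extended to $o$, the paths cut the polygon into $k$ sectors. Sector $j$ contains $a_j$, $R_j$ and $L_{j+1}$. A site $c_j\in R_j\cap L_{j+1}$ is a *contact*. A *circuit* is a choice of contacts $c_1,\dots,c_k$ such that each $\eta_j$ first meets $c_{j-1}$ before it first meets $c_j$.

In the *alternating model* with $k$ even, the $a_j$ have alternating colours and the sites have independent fair colours. For $k$ odd, do the same on the double cover branched at $o$, giving opposite colours to the two lifts of each vertex. In both cases an interface starts from each boundary edge. If all $k$ interfaces reach a triangle containing $o$, they form a web.

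**Theorem 3.** The probability that a uniform colouring has an arm system equals the probability, in the alternating model, that the interfaces form a web with no circuit.

*Proof.* Call a web *compatible* with a colouring if the sites of $\bigcup R_j$ are black and the remaining sites of $\bigcup L_j$ are white. If $\bigcup(L_j\cup R_j)$ contains $n$ sites, compatibility has probability $2^{-n}$. This is also the probability of the web in the alternating model. The right walks of a compatible web contain an arm system. So it suffices to show that a colouring with an arm system has exactly one compatible web without circuit.

We lift to the universal cover of the polygon minus $o$, where each arm has a left side and a right side.

*Step 1. If $\eta$ is compatible and has no circuit, and $\gamma$ is any arm system, then $\eta_j$ does not cross $\gamma_j$.*

Otherwise let $v_j$ be the first left endpoint along $\eta_j$ that lies on $\gamma_j$. It is a black site, so $v_j\in R_{j-1}$. It lies strictly to the right of $\gamma_{j-1}$, so $\eta_{j-1}$ crosses $\gamma_{j-1}$ before meeting $v_j$. Hence $v_{j-1}$ exists, and $\eta_{j-1}$ meets it before $v_j$. Iterating, and using periodicity, the sites $c_{j-1}=v_j$ form a circuit.

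*Step 2. Uniqueness.*

Suppose $\eta$ and $\eta'$ are two such webs and $\eta_j\ne\eta'_j$. In the triangle where these paths first diverge, the third vertex $v$ lies, say, in $R_j\cap L'_j$. It is not a boundary vertex, since it would be both $a_j$ and $a_{j-1}$. So it is black, and $v\in R'_{j-1}$.

Take an arm system $\gamma$ inside the right walks of $\eta$. By Step 1 for $\eta'$, the site $v$ is weakly to the left of $\gamma_{j-1}$. But $v$ is in sector $j$ of $\eta$, and $\gamma_{j-1}$ is in sector $j-1$. This is a contradiction.

*Step 3. Existence.*

Choose an arm system $\gamma$ minimizing the sum over $j=1,\dots,k$ of the number of triangles to the left of $\gamma_j$, counted relative to a fixed reference system. In the region between $\gamma_{j-1}$ and $\gamma_j$, regard $\gamma_{j-1}$ as white and $\gamma_j$ as black. Let $\eta_j$ be the interface from $a_{j-1}a_j$. It cannot leave the region, so it reaches a triangle containing $o$. These paths form a web.

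Any choice of simple paths from $a_j$ to $o$ inside the right walks is an arm system weakly to the left of $\gamma$. By minimality,
$$\gamma_j\text{ is the only simple path from }a_j\text{ to }o\text{ in the right walk of }\eta_j.\tag{3}$$
The black sites of $L_{j+1}$ lie on $\gamma_j$, hence in $R_j$. So the web is compatible, and every contact $c_j$ lies on $\gamma_j$.

Suppose $(c_j)$ is a circuit. Let $e_j$ be the first edge crossed by $\eta_j$ with endpoint $c_{j-1}$. Build a walk from $a_j$ as follows: follow the right walk of $\eta_j$ up to $e_j$, go along $e_j$ to $c_{j-1}$, and follow $\gamma_{j-1}$ to $o$.

The first part of this walk avoids $c_j$. By (3) it also avoids the part of $\gamma_j$ after $c_j$. Since the sets $R_j$ are disjoint, the $k$ walks are disjoint except at $o$. They are black, and the $j$th is weakly to the left of $\gamma_j$ and avoids $c_j$. Erasing loops contradicts minimality. ∎

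## 3. The recurrence and a system of subordinators

Let $(S,S')$ be the driftless bivariate subordinator with Lévy density
$$\Pi(x,y)=\frac{4}{9\Gamma(1/3)^2}\int_0^\infty[(x+r)(y+r)]^{-5/3}\,dr .$$
Its Laplace exponent is
$$\Psi(\lambda,\lambda')=\frac{\lambda-\lambda'}{\lambda^{2/3}-\lambda'^{\,2/3}}.\tag{4}$$
Indeed, a beta integral gives $\Psi(\lambda,0)=\lambda^{1/3}$. Integrating $(\partial_x+\partial_y)\Pi$ by parts against $(1-e^{-\lambda x})(1-e^{-\lambda'y})$ then gives $(\lambda+\lambda')\Psi=\lambda^{4/3}+(\lambda\lambda')^{2/3}+\lambda'^{\,4/3}$, which is (4).

Inverting $1/\Psi$ gives the potential density $\frac{2}{3\Gamma(1/3)}(x+y)^{-5/3}$. At the first passage of $S$ over $x$, let $g(x)=xU$ be the value of $S'$ and let $xV$ be the overshoot of $S$. By scaling and the compensation formula, $(U,V)$ has density (1).

The same formula gives
$$E\frac{\lambda}{\lambda+U}=\int_0^\infty\lambda e^{-\lambda x}Ee^{-g(x)}\,dx=1-\frac{\Psi(0,1)}{\Psi(\lambda,1)}=\frac{\lambda-\lambda^{2/3}}{\lambda-1}.$$
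By uniqueness of Stieltjes transforms, $U$ has the decreasing density $c_0u^{-1/3}/(1+u)$, where $c_0=\sqrt3/(2\pi)$. The variable $V$ has the same density, being the overshoot of a $1/3$-stable subordinator. Thus $g(x)$ has density
$$p(x,y)=c_0\,\frac{(x/y)^{1/3}}{x+y}\,\mathbf 1_{y>0}.$$

Take $k$ independent copies $(S_j,S'_j)$, with associated maps $g_j$. For $q\in\mathbb R^k$, consider the inequalities
$$S_j(w_j)\ge q_j+S'_{j-1}(w_{j-1}),\qquad j=1,\dots,k,\tag{5}$$
in $w\in[0,\infty)^k$. Similar systems appear in [CM]. By right-continuity, (5) has a least solution if it has any. At this solution put
$$W(q)=\sum_j(S_j+S'_j)(w_j),\qquad Y(q)=q_1+S'_k(w_k).$$
Both are $\infty$ if there is no solution. Both are nondecreasing in $q$, and $W(\lambda q)$ has the law of $\lambda W(q)$.

Let $z=(x,y_1,\dots,y_{k-1})$ be a state of $\mathcal K$, and let $q=(x,-y_1,\dots,-y_{k-1})$. Start from $w=0$ and treat the inequalities cyclically. At step $n$, let $X_n$ be the deficit in the current inequality. If $X_n>0$, raise the corresponding $w_j$ just enough to satisfy it. This leaves a surplus $V_nX_n$ and adds $U_nX_n$ to the next deficit.

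By the strong Markov property the pairs $(U_n,V_n)$ are i.i.d. with density (1). The current deficit and the $k-1$ surpluses form a killed Markov chain $Z_n$ with $Z_1=z$ and kernel $\mathcal K$. For $z=e_1=(1,0,\dots,0)$ this is (2).

Every solution of (5) dominates each stage of this procedure. So the procedure ends at the least solution, and
$$W(q)=\sum_{n\le N}(1+U_n+V_n)X_n .$$

Write $\mathbf 1=(1,\dots,1)$, and let $r(\theta)$ be the spectral radius of $\mathcal K$ in degree $\theta\in[0,1/3)$.

**Lemma 4.** We have $\theta_k=\sup\{\theta\ge0:EW(\mathbf 1)^\theta<\infty\}\le1/3$. If $0<\theta_k<1/3$, then $\theta_k$ is the unique solution of $r(\theta)=1$.

*Proof.* If $V_n\ge1$ and $U_n,\dots,U_{n+k-1}\le1$, then $N<n+k$. So $N$ has an exponential tail, uniformly in $z$, and $r(0)<1$.

Clearly $W(e_1)\le W(\mathbf 1)$. Conversely, with positive probability $S_j(1)<1/2$ and $S'_j(1)>1$ for all $j$. On this event every solution for $q=e_1$ has all $w_j>1$, and the deficits at $w=\mathbf 1$ exceed $1/2$. There $W(e_1)$ dominates an independent copy of $W(\mathbf 1)/2$. So the two variables have the same critical moment $\theta^*$.

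Let $|\cdot|$ be the $\ell^1$ norm. Then
$$\|\mathcal K^n\|=\sup_{|z|=1}E_z[|Z_{n+1}|^\theta;N>n],\qquad |Z_{n+1}|\le1+W(\mathbf 1).$$
By Hölder's inequality, $\theta<\theta^*$ implies $r(\theta)<1$. This in turn implies that the series defining $\theta_k$ converges. Convergence of the series implies $\theta<1/3$, because $X_2=U_1$, and then $EW(e_1)^\theta<\infty$ by subadditivity. Hence $\theta_k=\theta^*$.

Finally, $r$ is finite and log-convex on $[0,1/3)$. It is less than $1$ below $\theta_k$ and at least $1$ above it. The last claim follows. ∎

## 4. Large $k$

We prove that $\theta_k=\rho_k(1+O(\rho_k^{1/8}))$. Together with Theorem 2 this gives Theorem 1. Write $\rho=\rho_k$. Constants in this section do not depend on $k$.

### Counting cycles

A *$q$-cycle* is a point $x\in(0,\infty)^k$ with $x_{j+1}=g_j(x_j)+q_{j+1}$ for all $j$. Each cycle gives a solution of (5), so $Y(q)\le x_1$. If $N\ge k$, the procedure of Section 3 ends at a cycle with $x_1=Y(q)$.

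**Lemma 5.** The $q$-cycles have intensity $\prod_jp(x_j,x_{j+1}-q_{j+1})\,dx$. For $q=0$, the $x_1$-marginal of this intensity is $\rho\,dx_1/x_1$.

*Proof.* Away from its starting point, a $1/3$-stable subordinator hits an interval of length $\delta$ with probability $O(\delta^{2/3})$. A union bound shows that the closed ranges of $S_j$ and $q_j+S'_{j-1}$ have no common point in $(0,\infty)$.

A cycle is therefore a choice of one jump of each subordinator, subject to $y_{j-1}+q_j\in I_j$. Here $I_j$ is the interval jumped over by $S_j$, and $y_j$ is the value of $S'_j$ after the jump. The jumps have an intensity of the form $M_y(dI)\,dy$, and $M_y(\{I\ni x\})=p(x,y)$ almost everywhere. Independence and integration over the $I_j$ give the first claim.

For $q=0$ and $x_j=e^{t_j}$, the intensity is
$$\prod_j\frac{c_0\,dt_j}{2\cosh((t_j-t_{j+1})/2)}.$$
The Fourier transform of $c_0/(2\cosh(t/2))$ is $\sqrt3/(2\cosh\pi y)$. So the $t_1$-marginal has density
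$$\frac1{2\pi}\int_{\mathbb R}\Big(\frac{\sqrt3}{2\cosh\pi y}\Big)^kdy=\rho .\qquad∎$$

The density $p(x,y)$ decreases in $y>0$. It also satisfies
$$p(x,y-1)\le\Big(\frac y{y-1}\Big)^{4/3}p(x,y)\quad(y>1),\qquad p(x,y+d)\le\Big(\frac y{y+d}\Big)^{1/3}p(x,y)\quad(d>0).$$
Lemma 5 therefore gives three bounds.

* **(a)** If $q_1=1$ and the other $q_j$ are $\le0$, the mean number of cycles with $2\le x_1\le e^L$ is at most $\rho(L+C)$.
* **(b)** If $q=e_1$, this mean is at least $\rho(L-\log2)$.
* **(c)** If $q=-d$ with all $d_j>0$, the mean number of cycles with $x_1\le e^L$ is at most $\rho(3+\log_+(e^L/d_1))$.

**Lemma 6.** If $L\ge1$ and $\rho(3+2L)\le1$, then
$$P(Y(e_1)\le e^L)\ge\rho(L-\log2)\big(1-\rho(3+2L)\big)-CLe^{-2L/3}.$$

*Proof.* Distinct cycles are strictly ordered in every coordinate, and they use different jumps of every subordinator. The probability is at least the mean number of cycles with $x_1\in[2,e^L]$ that have no later cycle in this window.

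Consider a cycle that uses jumps at times $w_j$, and let $d_j=S_j(w_j)-x_j$. By the compensation formula, the increments after these times are fresh copies of the subordinators. Later cycles are $(-d)$-cycles of these copies. If $d_1\ge e^{-L}$, then by (c) a later cycle in the window has conditional probability at most $\rho(3+2L)$.

It remains to count the cycles with $d_1<e^{-L}$. In Lemma 5, replace $p(x_1,\cdot)$ by the density of $g_1(x_1)$ on the event that the overshoot is below $e^{-L}$. Its mass is at most $P(V<e^{-L})\le Ce^{-2L/3}$. Bound $p(x_k,x_1-1)$ by $1/(x_1-1)$ and integrate. The mean number of these cycles is at most $CLe^{-2L/3}$. Now apply (b). ∎

### From cycles to the exponent

Given the past, $X_{n+1}/X_n$ equals $U_n$ minus a nonnegative constant. Since the density of $U$ is decreasing, for every initial state and every $F\ge0$,
$$E_z[F(X_2/X_1,\dots,X_{t+1}/X_t);N>t]\le EF(U_1,\dots,U_t).\tag{6}$$

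The variable $\log U$ has exponential moments and mean $\mu=\pi/\sqrt3>0$. Put $\varepsilon=\rho^{1/8}$. Chernoff's bound gives
$$P\big(|\log(U_1\cdots U_t)-\mu t|>\varepsilon t\big)\le2e^{-c\varepsilon^2t}.\tag{7}$$
Let $n$ and $m$ be the least multiples of $k$ above $\rho^{-1/2}$ and $\rho^{-1/4}$. A quantity is *negligible* if it is smaller than every power of $\rho$. By scaling we may take $X_1=1$.

*Lower bound on $\theta_k$.* On $\{N>n\}$ we have $X_{n+1}\le Y(q)\le Y(e_1)$. Apply Lemma 6 with $L=(\mu-\varepsilon)n$. By (6) and (7), the probability of $\{N>n,\ X_{n+1}\le e^L\}$ is negligible. So, uniformly in $z$,
$$P_z(N\le n)\ge\rho\mu n(1-C\varepsilon).$$
For $\theta\le\rho$, (6), (7) and the Cauchy–Schwarz inequality now give
$$E_z[X_{n+1}^\theta;N>n]\le\exp\big(\theta(\mu+\varepsilon)n-\rho\mu n(1-C\varepsilon)\big)+\text{negligible}.$$
If $\theta=\rho(1-C'\varepsilon)$ with $C'$ large, the right side is less than $1$. By the Markov property the series defining $\theta_k$ converges. Hence $\theta_k\ge\rho(1-C'\varepsilon)$.

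*Upper bound on $\theta_k$.* We claim that, uniformly in $z$,
$$P_z(m<N\le n+m)\le a:=\rho\mu n(1+C\varepsilon).\tag{8}$$
On this event $Y(q)$ is the first coordinate of a cycle, and
$$X_{m+1}\le Y(q)\le1+\sum_{i\le n+m}U_1\cdots U_i .$$
By (6) and Chernoff's bound, $2\le Y(q)\le e^{(\mu+\varepsilon)(n+m)}$ except with negligible probability. So (a) proves (8).

Now start from $e_1$. Let $P_i=P(N>in+m)$ and $P_{-1}=1$. Here $N\ge k$ and $Y(e_1)\ge1+U_1\cdots U_k$, which exceeds $2$ with probability tending to $1$. The same use of (a) therefore gives $P_0\ge1/2$ for large $k$.

The Markov property and (8) give
$$P_i-P_{i+1}\le aP(N>in)\le aP_{i-1}.$$
By induction $P_{i+1}/P_i\ge1-2a$ for $i\ge0$. It follows that $P_{i+1}/P_i\ge1-a/(1-2a)$ for $i\ge1$. Thus, along $t=in+m$,
$$P(N>t)\ge c\,e^{-\rho\mu t(1+C\varepsilon)}.$$
Since $\varepsilon^2\gg\rho$, (6) and (7) show that for large $t$,
$$E[X_{t+1}^\theta;N>t]\ge\tfrac12e^{\theta(\mu-\varepsilon)t}P(N>t).$$
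This diverges when $\theta\ge\rho(1+C'\varepsilon)$. Hence $\theta_k\le\rho(1+C'\varepsilon)$. ∎

## 5. The scaling limit

From now on $k$ is fixed. Take distinct points $\zeta_1,\dots,\zeta_k$ in counterclockwise order on the unit circle. Approximate $\{\varepsilon<|z|<1\}$ by the triangular lattice of mesh $\delta$. Join a new vertex $o$ to the inner boundary, and a new vertex $a_j$ to the outer arc from $\zeta_j$ to $\zeta_{j+1}$. After adding the edges $a_{j-1}a_j$, we are in the setting of Theorem 3.

We use the convergence of percolation explorations to SLE$_6$ in varying domains [S, CN1, CN2], in the following form.

> **(P)** As $\delta\to0$, the interfaces of the alternating model converge jointly in law to curves $\eta_1,\dots,\eta_k$, consistently in $\varepsilon$. Explore initial segments of these curves, and let $D$ be the complementary component containing $0$. Call the exploration *alive* if no tip has been disconnected from $0$. This does not depend on the order of exploration. If an alive exploration is obtained by running the curves one at a time up to stopping times, then the continuation of $\eta_j$ is, until death, a chordal SLE$_6$ in $D$ towards the tip of $\eta_{j+1}$.

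The parity of $k$ plays no role here. On the lattice, until death, each continuation is exactly a chordal percolation exploration.

Lift the curves to the universal cover of the punctured disk. A *contact* is a pair of times $(u_j,v_j)$ with $\eta_j(u_j)=\eta_{j+1}(v_j)$. A *circuit* is a $k$-periodic choice of contacts with $v_{j-1}\le u_j$ for all $j$. Let $E_\varepsilon$ be the event that all the curves reach $\{|z|=\varepsilon\}$ and that, stopped there, they have no circuit.

**Lemma 7.** For $\varepsilon\le1/4$, we have $c(\zeta)\,\varepsilon^{\xi_k}\le P_\zeta(E_\varepsilon)\le C\varepsilon^{\xi_k}$. Here $c(\zeta)>0$, and $C$ does not depend on $\zeta$.

*Proof.* We first show that the probability in Theorem 3 converges to $P_\zeta(E_\varepsilon)$, by the close-encounter argument of [CN1]. Couple the interfaces so that they converge almost surely.

The half-plane three-arm exponent exceeds $1$, and the polychromatic six-arm exponent exceeds $2$ [SW]. By the first fact, the hitting of the inner circle is stable under the limit, and no contact lies on either circle. By the second, no point is visited three times by the stopped curves. In particular the inequalities in a circuit are strict.

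A subsequential limit of lattice circuits is a circuit. Conversely, suppose a continuum contact has no lattice contact within distance $R$. For every $r<R$ and small $\delta$, four interface strands cross the annulus of radii $r$ and $R$ around it. Either there are at least six strands, or each of the two regions between the two interfaces contains two disjoint arms. In both cases there are six arms, not all of one colour. A union bound excludes this as $r\to0$.

So each contact is a limit of lattice contacts. Their times converge because there are no triple visits. Each circuit is therefore a limit of lattice circuits, and the convergence follows.

Let $\pi^+(\varepsilon)$ and $\pi^-(\varepsilon)$ be the upper and lower limits, as $\delta\to0$, of the probability of $k$ disjoint black crossings. Prescribing the landing arcs costs a constant factor [N, Theorem 11]. Theorem 3 then gives
$$c(\zeta)\pi^+(\varepsilon)\le P_\zeta(E_\varepsilon)\le\pi^-(\varepsilon).$$
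Finally, quasi-multiplicativity [BN, Section 2.1] over successive annuli of ratio $\varepsilon$ gives $\pi^+(\varepsilon)\ge c\,\varepsilon^{\xi_k}$ and $\pi^-(\varepsilon)\le C\varepsilon^{\xi_k}$. ∎

## 6. Quantum lengths

### Quoted results

Let $B$ be the spectrally negative $3/2$-stable process with $E_0e^{\lambda B_t}=e^{t\lambda^{3/2}}$. We use the following facts [B, Chapters VII–VIII; Ch].

* **(S1)** $P_x(B>0\text{ on }[0,t])\le Cx^{1/2}t^{-1/3}$, and $\sup_{[0,1]}B$ has all moments.
* **(S2)** Weighting the process killed below $0$ by $(B_t/x)^{1/2}$ gives a probability law $P_x^\uparrow$. It converges to a law $P^\uparrow_0$ as $x\to0$, and $P_x^\uparrow(\inf B>y)=(1-y/x)_+^{1/2}$. The increments after the overall minimum are independent of the earlier path and have law $P_0^\uparrow$. Under $P_0^\uparrow$ the last-passage times form a subordinator with exponent $\lambda^{2/3}$.
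* **(S3)** The descending ladder times and depths $(I_w,H_w)$ of $B$ form a bivariate subordinator. Its exponent at $(\lambda',\beta)$ is $(\lambda'-\beta^{3/2})/(\lambda'^{\,2/3}-\beta)$.

Let $\gamma=\sqrt{8/3}$ and $Q=2/\gamma+\gamma/2$. Let $h$ be the free-boundary Gaussian free field on the unit disk with mean zero on the circle. For $s\ge-1/2$ put $a=\gamma s/2$. Let $m_s$ be the law of
$$\phi=h-(Q+a)\log|\cdot|+c\qquad\text{under }P(dh)\,e^{ac}\,dc .$$
Let $\ell$ be the total mass of the quantum boundary measure $\nu_\phi$. Changing variables from $c$ to $\ell$ gives
$$m_s=C_s\int_0^\infty\ell^{s-1}P_{s,\ell}\,d\ell ,$$
where the $P_{s,\ell}$ are probability measures and $C_s=(2/\gamma)E[|\nu_h|^{-s}]<\infty$.

The law of $\bar\nu=\nu_\phi/\ell$ under $P_{s,\ell}$ does not depend on $\ell$. Its distribution function is almost surely Hölder continuous, with a deterministic exponent [RV].

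* **(Q1)** $P_{-1/2,\ell}$ describes a quantum disk of boundary length $\ell$, weighted by its area, with an area-sampled point mapped to $0$ [ARS, Theorem 3.4]. The mean area of a quantum disk is proportional to $\ell^2$.
* **(Q2)** Run an independent chordal SLE$_6$ on a quantum disk for quantum natural time $t$. Before the target is reached, the left and right boundary lengths are two independent copies of $B$, killed when either becomes nonpositive and weighted by $(\ell_t/\ell_0)^{-5/2}$, where $\ell_t$ is their sum. Given these processes, the unexplored surface and the bubbles cut off at the jumps are independent quantum disks with the corresponding boundary lengths [GM, Theorems 1.1 and 1.2].

Quantum natural time is a local function of the curve and the field [DMS]. In particular it does not depend on the order of exploration.

### Exploring $k$ curves

Sample $\phi$ from $P_{s,1}$ and $\zeta_1$ from $\bar\nu$. Place the other $\zeta_j$ at successive quantum distances $1/k$. Given these points, sample the curves independently of $\phi$. Call the resulting law $\mathbf P_s$.

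A *schedule* is a deterministic finite list of moves, each of which runs one curve for a given quantum time. A *round of length $T$* runs $\eta_1,\dots,\eta_k$ in this order, each for time $T$.

Let $\ell_j$ be the quantum length of the arc of $\partial D$ from tip $j$ to tip $j+1$, and let $\ell=\sum\ell_j$. Let $B^j$ be the process that records $\ell_j$ during the moves of $\eta_j$ and $\eta_{j+1}$. Write $\mathbf B=(B^j)$. The symbol $E$ refers to independent copies of $B$ started from $1/k$, and "positive" means that all of them stay positive. For every schedule,
$$\mathbf E_{-1/2}[F(\mathbf B);\text{alive}]=E[\ell^{-1/2}F(\mathbf B);\text{positive}].\tag{9}$$
Moreover, given $\mathbf B$ and survival, the surface $(D,\phi,0)$ has law $P_{-1/2,\ell}$.

For one move this follows from (Q1) and (Q2), since requiring the marked point to lie in the unexplored surface contributes the factor $(\ell_t/\ell_0)^2$. The other tips survive exactly when the two adjacent lengths stay positive. Shifting a length-typical boundary point by a given length preserves its law. So (P) allows us to iterate.

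We next change $s$, using the reweighting idea of [AHS, ARS]. Let $\mathrm{CR}$ be the conformal radius of $D$ seen from $0$. Let $\bar\nu'$ be the normalized boundary measure after $D$ is mapped to the unit disk with $0$ fixed. Put
$$\Delta(s)=\frac{4s^2-1}{12}.$$

**Lemma 8.** Stop an exploration by a rule that uses only the curves and the field near the explored set. Let $F\ge0$ be a function of its length data. Suppose that under $\mathbf P_{-1/2}$, given these data and on $\{F>0\}$, the surface $(D,\phi,0)$ has law $P_{-1/2,\ell}$. Then for every rotation-invariant $G\ge0$,
$$\mathbf E_s[\mathrm{CR}^{-\Delta(s)}F\,G(\bar\nu')]=\mathbf E_{-1/2}[\ell^{s+1/2}F]\;\mathbf E_s[G(\bar\nu)].$$

*Proof.* Let $\Theta_u$ be the average of $\phi$ on $\{|z|=e^{-u}\}$, minus $Qu$. Under $m_s$ it is a Brownian motion with drift $a$ started from $c$. Put $a_0=-\gamma/4$, so that $\Delta(s)=(a^2-a_0^2)/2$. Define
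$$M_u=\exp\big((a-a_0)\Theta_u-\Delta(s)u\big).$$
By Girsanov's theorem, for the field outside radius $e^{-u}$,
$$\frac{dP_{s,\ell}}{dP_{-1/2,\ell}}=\frac{C_{-1/2}}{C_s}\,\ell^{-s-1/2}M_u.\tag{10}$$

Work on the event $e^{-n-1}<\operatorname{dist}(0,\partial D)\le e^{-n}$, and take $u=n+2$. This event, and on it $F$, $D$ and $\bar\nu'$, are determined by the curves and the field outside radius $e^{-u}$. Condition on these data under $\mathbf P_{-1/2}$.

Let $\tau=-\log\mathrm{CR}$, and use primes for the uniformized surface. By Koebe's theorem, the preimage of $\{|z|\le e^{-5}\}$ lies inside radius $e^{-u}$. Its conformal radius is $e^{-\tau-5}$. By the Markov property of the field, $\Theta'_5$ is conditionally Gaussian with mean $\Theta_u+a_0(\tau+5-u)$ and variance $\tau+5-u$. The conditional mean of $M'_5$ is therefore $M_ue^{\Delta(s)\tau}$.

Apply (10) with $\ell=1$ and sum over $n$. The left side of the lemma becomes
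$$(C_{-1/2}/C_s)\,\mathbf E_{-1/2}[M'_5\,F\,G(\bar\nu')].$$
Now condition on the length data and apply (10) to the remaining surface. ∎

We also need a move that may end in death. A *free move* runs $\eta_j$, continued as a chordal SLE$_6$, for time $t$ or until it separates $0$ from its target. Let $\ell$ and $\ell'$ be the lengths of $\partial D$ before and after the move. By (Q1) and (Q2), Lemma 8 still applies. For $s>0$ we claim that
$$\mathbf E_{-1/2}[\ell'^{\,s+1/2}\mid\text{earlier lengths}]\le C\ell^{1/2}(\ell+t^{2/3})^s.\tag{11}$$

Indeed, by area weighting, the left side is $\ell^{-2}$ times the mean, in the setting of (Q2), of $\ell_t^{s+5/2}+\sum J^{s+5/2}$. The sum is over the jump sizes $J$ up to time $t$.

Write the Lévy density of the jump sizes as $cJ^{-5/2}$, and the current left and right lengths as $x$ and $y$. Under the unweighted law, left jumps contribute at rate
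$$\ell^{5/2}\int_0^xcJ^s(x+y-J)^{-5/2}\,dJ\le\ell^{5/2}(x+y)^s\int_y^\infty cJ^{-5/2}\,dJ .$$
The last integral is the killing rate of the right length. Right jumps are symmetric. So the sum, like the term $\ell_t^{s+5/2}$, has mean at most $\ell^{5/2}E\sup_{u\le t}(\ell_u)_+^s$. Now (S1) gives (11).

### Contacts are subordinators

Give the points of the $j$th arc a length coordinate, which they keep while they remain on $\partial D$. During a move, the tip touches the arc present at an earlier time of that move exactly at the running minimum times of $B^j$ since that time, and at their limits. A contact occurs when one tip reaches a coordinate last occupied by the other. Thus, for every schedule, the contacts are functions of $\mathbf B$.

Explore every curve up to time $T$. Let $\mathbf Q_T$ be $\mathbf P_{-1/2}$ weighted by
$$\mathbf 1_{\rm alive}\;\ell^{1/2}\prod_j(k\ell_j)^{1/2}.$$
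This weight does not depend on the schedule. By (9), for any schedule the $B^j$ are independent under $\mathbf Q_T$, with law $P^\uparrow_{1/k}$. Put
$$\Phi(T)=\mathbf Q_T(\text{no circuit}).$$

**Proposition 9.** If $\theta<\theta_k$, then $\Phi(T)\le CT^{-\theta}$ for $T\ge1$. If $\theta>\theta_k$, then $\Phi(T)\ge T^{-\theta}$ for arbitrarily large $T$.

*Proof.* Use a single round, and consider one sector. Write
$$R_u=B^j_u,\qquad L_v=B^j_{T+v}-B^j_T\qquad(0\le u,v\le T).$$
Let $(I,H)$ be the ladder process of $L$. Let $\Lambda(y)=\sup\{u:R_u\le y\}$, with $\sup\emptyset=0$. List first the time of the curve that was explored first. The contact set is then the closure of
$$\{(\Lambda(H_w),I_w):\ \Lambda(H_w)>0\}.\tag{12}$$

Compare this with the *infinite model*, in which $R$ has law $P_{1/k}^\uparrow$ for all time and $L$ is an independent unconditioned copy of $B$ started from $0$. Fix $w$. In the finite model, on $\{I_w<T\}$, the pair $(R|_{[0,T]},L|_{[0,I_w]})$ has density
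$$\big(k(R_T-H_w)_+\big)^{1/2}\,\mathbf 1_{\{R>0\text{ on }[0,T]\}}$$
with respect to two unconditioned processes. By (S2), it has the same density in the infinite model on $\{I_w<T,\ \Lambda(H_w)<T\}$. Hence the contact set has the law of the set (12) in the infinite model, restricted to $[0,T]^2$.

In the infinite model, let $(A,A')$ be the first point of (12). By (S2) and (S3), the later increments are independent of $(A,A')$. They form a subordinator whose exponent is obtained by putting $\beta=\lambda^{2/3}$ in (S3). This exponent is exactly (4), and it is symmetric.

The $k$ contact sets are therefore the closed ranges of independent processes $(A_j+S_j,\,A'_j+S'_j)$. The pair $(A_j,A'_j)$ has the law of $(A,A')$ for $j<k$, and of $(A',A)$ for $j=k$. Since circuits have strict inequalities, they correspond to solutions of (5) with
$$q_j=A'_{j-1}-A_j .$$

The delays have all moments of order less than $1/3$. To see this, let $w_1$ be the first passage time of $H$ over $1/k$. Then $A'\le I_{w_1}$, which is controlled by (S1). Also $A\le\Lambda(H_{w_1})$. Here $H_{w_1}$ is independent of $R$ and has all moments of order less than $1/2$. The time $\Lambda(y)$ is stochastically at most $y^{3/2}$ times a positive $2/3$-stable variable.

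Both $\{A<1,A'>2\}$ and $\{A'<1,A>2\}$ have positive probability. Indeed, we may require $\inf R>1/(2k)$, and require $L$ to pass $-1/(2k)$ by a jump into $(-1,-1/k)$. The time of this jump and the last visits of $R$ to $[1/k,1]$ can then be made early or late independently. So with positive probability all $q_j\ge1$.

Let $\Xi$ be the largest time in the least circuit. Then
$$\frac{W(q)}{2k}\le\Xi\le\max_j(A_j\vee A'_j)+W(q).$$
By monotonicity, scaling and Lemma 4, the critical moment of $\Xi$ is $\theta_k$. Since $P(\Xi>T)\le\Phi(T)\le P(\Xi\ge T)$, both claims follow. ∎

## 7. Proof of Theorem 2

Put $s_k=(k+3\theta_k)/2$. We must show that $\xi_k=\Delta(s_k)$.

### The inequality $\xi_k\ge\Delta(s_k)$

Fix $1/2<s<s_k$. For $T\in\{1,2,4,\dots\}$ and $i\le k$, perform two rounds of length $T$, and then a free move of $\eta_i$ of length $2T$. Let $\mathcal A$ be the event that the exploration survives both rounds and has no circuit after the first. By Lemma 8, (9) and (11),
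$$\mathbf E_s[\mathrm{CR}^{-\Delta(s)};\mathcal A]\le C\,E[(\ell+T^{2/3})^s;\mathcal A],$$
where $\ell$ is the total length after two rounds.

By (S1), the conditional probability of surviving the second round is at most $CT^{-k/3}\prod_j\ell_j^{1/2}$, with the lengths taken after the first round. Also by (S1), the event $\ell>T^{2/3+\delta}$ contributes less than any power of $T$. Hence, for $\theta<\theta_k$ and $\delta>0$, Proposition 9 gives
$$\mathbf E_s[\mathrm{CR}^{-\Delta(s)};\mathcal A]\le C\,T^{2s/3+s\delta-k/3-\theta}.$$
For $\theta$ close to $\theta_k$ and $\delta$ small, this is summable over dyadic $T$.

On $E_\varepsilon$, let $\sigma$ be the least quantum time at which a curve reaches radius $\varepsilon$, and let $\eta_i$ be that curve. If $\sigma>2$, choose $T$ with $2T<\sigma\le4T$. Then $\mathcal A$ occurs, and $\mathrm{CR}\le4\varepsilon$ after the free move. If $\sigma\le2$, use a single free move of length $2$ and (11).

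Markov's inequality and a union bound give $\mathbf P_s(E_\varepsilon)\le C\varepsilon^{\Delta(s)}$. By Lemma 7, $\xi_k\ge\Delta(s)$. Let $s\uparrow s_k$.

### The inequality $\xi_k\le\Delta(s_k)$

It suffices to show that $s>1/2$ and $\Delta(s)<\xi_k$ imply $s\le s_k$. Fix $\theta>\theta_k$ and a small $\delta>0$. Take $T$ large with $\Phi(T)\ge T^{-\theta}$. Constants multiplying $\delta$ below do not depend on $\delta$.

Explore up to time $T$ in $m=\lceil T^\delta\rceil$ equal rounds, and put $b=(T/m)^{2/3}$. Call a round *good* if, in each of its moves, both changing lengths end at least $2b$ above their initial values and never fall more than $b$ below them. After a good round, each curve contains an arc of $\partial D$ of quantum length at least $b$.

By scaling and (S2), under $\mathbf Q_T$ each round is good with conditional probability bounded below. Except with probability smaller than any power of $T$, some round is good and the total length stays below $T^{2/3+\delta}$. So there is a deterministic round at whose end the event
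$$\mathcal B=\{\text{no circuit so far, this round is good, }\ell\le T^{2/3+\delta}\}$$
has $\mathbf Q_T$-probability at least $T^{-\theta}/(2m)$. Stop there. Removing the weight $\prod_j(k\ell_j)^{1/2}$ gives
$$E[\ell^s;\ \mathcal B,\ \text{positive}]\ge T^{2s/3-k/3-\theta-C\delta}.\tag{13}$$

Let $G$ be the indicator that every arc of normalized quantum length at least $T^{-2\delta}$ has Euclidean length at least $T^{-C\delta}$. By Hölder continuity, $\mathbf E_sG\ge1/2$ for a suitable $C$ and large $T$.

On $\mathcal B\cap\{G(\bar\nu')=1\}$, every curve has harmonic measure at least $T^{-C\delta}$ in $D$, seen from $0$. By Beurling's estimate, every curve has come within distance $\mathrm{CR}\cdot T^{C'\delta}$ of $0$. If also $e^{-n-1}<\mathrm{CR}\le e^{-n}$, then $E_\varepsilon$ occurs for $\varepsilon=e^{-n}T^{C'\delta}$, provided $\varepsilon\le1/4$. For larger $\varepsilon$ the probability bound $C\varepsilon^{\xi_k}$ is trivial. Lemma 7 now gives
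$$\mathbf E_s[\mathrm{CR}^{-\Delta(s)}G(\bar\nu');\ \mathcal B,\ \text{alive}]\le C\sum_{n\ge0}e^{\Delta(s)n}\big(e^{-n}T^{C'\delta}\big)^{\xi_k}\le CT^{C''\delta}.$$

By Lemma 8 and (9), the left side is at least half of the expectation in (13). Let $T\to\infty$, then $\delta\to0$ and $\theta\downarrow\theta_k$. We obtain $2s/3\le k/3+\theta_k$, that is, $s\le s_k$.

Thus $\xi_k=((k+3\theta_k)^2-1)/12$. The inequalities $\alpha_k<\xi_k<\alpha_{k+1}$ of [BN] give $0<\theta_k<1/3$, and Lemma 4 then gives the spectral statement. This proves Theorem 2. With Section 4, it also proves Theorem 1. ∎
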